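# Symbolic powers can need arbitrarily many generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any field, the number of generators of the symbolic powers of a prime ideal in a fixed power series ring can exceed any prescribed function. For homogeneous primes in polynomial rings, the exponent of growth can be exponential in the number of variables, which disproves a conjecture of Dao and Montaño. We also construct complete normal local domains of infinite Frobenius complexity in every prime characteristic, answering a question of Enescu and Yao.

## 1. Introduction

Let $I$ be an ideal of a Noetherian local ring $(R,\mathfrak m)$. The minimal number of generators $\mu(I^n)$ is $O(n^{\ell(I)-1})$, where $\ell(I)\le\dim R$ is the analytic spread. For the symbolic powers $I^{(n)}=\bigcap_{\mathfrak p\in\operatorname{Min}(I)}(I^nR_{\mathfrak p}\cap R)$, the *symbolic analytic spread* is
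$$s\ell(I)=\inf\{t:\mu(I^{(n)})=O(n^{t-1})\}.$$
We consider three open problems.

1. Is $s\ell(I)$ always finite? See [DM, §5] and [Mo, §1].
2. Is $s\ell(I)\le\dim R$, as conjectured by Dao and Montaño [DM, Conjecture 5.1]?
3. Is the Frobenius complexity of every complete normal local ring of prime characteristic finite? This was asked by Enescu and Yao [EY, Question 4.11].

**Previous results.** Under mild hypotheses, $s\ell(I)$ is finite when $\dim R/I\le2$ (Dutta; see [DM]) and when $\dim R/I\le3$ [DM, Corollary 3.6]. Problem 3 has a positive answer when the anticanonical cover is Noetherian [EY] and in dimension at most four [DM, Corollary 3.16].

The strongest general result is due to Montaño [Mo]: Problems 1 and 3 have positive answers for rings essentially of finite type over a field. His proof gives $\mu(I^{(n)})=O(n^{d2^{d+1}})$ in a polynomial ring in $d$ variables. He leaves Problem 2 and the case of general Noetherian rings open. In a related direction, Hà and Trung [HT] found homogeneous primes whose symbolic powers have minimal generators of degree quadratic in $n$.

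**New results.** All three problems have negative answers. Throughout, $k$ is an arbitrary field.

**Theorem A.** *For every function $\psi:\mathbb Z_{>0}\to\mathbb Z_{>0}$ there is a prime ideal $P\subset k[[x_1,\dots,x_{52}]]$ of height $14$ such that $\mu(P^{(n)})\ge\psi(n)$ for all $n\ge1$.*

**Theorem B.** *For every $r\ge0$ there are a homogeneous prime ideal $P\subset k[x_1,\dots,x_{2r+33}]$ of height $9$ and a constant $c>0$ such that $\mu(P^{(n)})\ge c\,n^{2^r-17}$ for all $n\ge1$.*

**Theorem C.** *If $\operatorname{char}k=p>0$, there is a complete normal local domain of dimension $53$, with coefficient field $k$, whose Frobenius complexity is infinite.*

For $r=6$, Theorem B gives $s\ell(P)\ge48$ in dimension $45$. Thus the Dao–Montaño conjecture fails even where finiteness is known, and Questions 5.2 and 5.3 of [DM] also have negative answers.

Let $s(d)$ be the supremum of $s\ell(P)$ over homogeneous primes in $d\ge33$ variables. Theorem B and Montaño's bound give
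$$2^{\lfloor(d-33)/2\rfloor}-16\le s(d)\le d\,2^{d+1}+1,$$
so $s(d)=2^{\Theta(d)}$.

An ideal generated in degrees at most $e$ needs at most $(e+1)^d$ generators. Hence, for every $b$, some homogeneous prime has symbolic powers whose generator degrees and regularity grow faster than $n^b$. This goes beyond the quadratic growth in [HT]. We have not tried to minimize the numbers of variables.

**The index of reducibility.** Cuong, Quy and Truong [CQT] compute the index of reducibility $\operatorname{ir}(J)$, the number of components in an irredundant irreducible decomposition of $J$, by counting socles:
$$\operatorname{ir}(J)=\sum_{\mathfrak p\in\operatorname{Ass}R/J}\dim_{k(\mathfrak p)}\operatorname{Soc}(R/J)_{\mathfrak p}.$$
By relating these socles to the graded pieces of one fixed module, they prove that $\operatorname{ir}(I^n)$ and $\operatorname{ir}(I^{(n)})$ are eventually polynomial. For a prime $P\ne\mathfrak m$, the socle of $R/\mathfrak mP^{(n)}$ is $P^{(n)}/\mathfrak mP^{(n)}$, so their formula gives
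$$\mu(P^{(n)})=\operatorname{ir}(\mathfrak mP^{(n)})-\operatorname{ir}(P^{(n)}).$$
For primes, Problem 1 therefore asks whether their polynomial bound survives multiplication by $\mathfrak m$.

**Method.** Socle dimensions and graded pieces also appear in our lower bounds. We arrange that a graded piece of an $n$th symbolic power surjects onto the Matlis dual of
$$k[t_1,\dots,t_4]/(t_1^M,\dots,t_4^M,\ t_1t_2-t_3t_4),$$
with $M$ enormous compared with $n$. The number of generators of this dual is an index of reducibility, and is at least $2M-1$. The main new tool is the realization theorem of Section 3.

Several known ideas enter. Points on a plane cubic as a source of non-finite generation go back to Rees and Nagata. Extra variables that separate exponents appear in the example of Hà, Nguyen and Nguyen studied in [HT]. Lemma 3.4 uses the Newton–Tougeron implicit function argument, and Lemma 4.1 is in the spirit of Mayr and Meyer's repeated squaring [MM]. Section 5 uses Hecke–Mahler series and two interlaced Liouville numbers, as in Erdős [Er]. Gignac [Gi] used a similar approximation mechanism for intersection multiplicities.

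## 2. Generators and socles

For a finitely generated module $M$ over any Noetherian ring, put
$$\mu(M)=\max_{\mathfrak p}\dim_{k(\mathfrak p)}M\otimes k(\mathfrak p).$$
This does not increase under quotients or base change, and it is unchanged by faithfully flat base change. Over a local ring it is the minimal number of generators. The same holds for a graded module over an $\mathbb N$-graded ring with local degree-zero part; there $\mu$ is unchanged by completion at the homogeneous maximal ideal.

If $I\subset A[y_1,\dots,y_N]$ is homogeneous in $y$, its component of degree $T$ satisfies
$$\mu_A(I_T)\le(T+1)^{N-1}\mu(I).\tag{1}$$
Indeed, for each prime $\mathfrak p$ of $A$, the $k(\mathfrak p)[y]$-module $I\otimes_Ak(\mathfrak p)$ has at most $\mu(I)$ homogeneous generators, all of nonnegative degree.

Put $q=t_1t_2-t_3t_4$.

**Lemma 2.1.** *Let $B$ be $k[t_1,\dots,t_4]$ or $k[[t_1,\dots,t_4]]$, and let $M\ge1$. The module $Z_M\subset B^5$ of relations on $t_1^M,\dots,t_4^M,q$ satisfies*
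$$\mu(Z_M)\ge\operatorname{ir}(t_1^M,\dots,t_4^M,q)\ge2M-1.$$

*Proof.* Let $\mathfrak t=(t_1^M,\dots,t_4^M)$. The last coordinate maps $Z_M$ onto
$$(\mathfrak t:q)/\mathfrak t=\operatorname{Hom}_B\big(B/(\mathfrak t,q),B/\mathfrak t\big).$$
Since $B/\mathfrak t$ is Artinian Gorenstein, this is the Matlis dual of $B/(\mathfrak t,q)$. Its number of generators is $\dim_k\operatorname{Soc}B/(\mathfrak t,q)$, which equals $\operatorname{ir}(\mathfrak t,q)$ by [CQT, Lemma 2.3].

Identify $k[t]/(q)$ with $k[u_1v_1,u_2v_2,u_1v_2,u_2v_1]$. A monomial $u_1^au_2^bv_1^cv_2^d$ with $a+b=c+d$ lies in the image of $\mathfrak t$ exactly when $\max(a,b)\ge M$ and $\max(c,d)\ge M$. The $2M-1$ monomials with $a=b=M-1$ are not in this ideal, but their products with every $t_i$ are. ∎

## 3. The realization theorem

For $\mathbf f\in A^\rho$ and $\mathbf D\in\mathbb Z_{>0}^\rho$, write $\mathbf f^{\mathbf D}=f_1^{D_1}\cdots f_\rho^{D_\rho}$. An *exponential matrix with $\rho\ge 1$ parameters* over $A$ is a family
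$$\Phi(\mathbf D)=\sum_{i=1}^h\mathbf f_i^{\mathbf D}\,\Phi_i,$$
where the $\mathbf f_i\in A^\rho$ and the matrices $\Phi_i$ over $A$ are fixed. Its *format* consists of $\rho$, $h$ and the size of the matrices.

**Theorem 3.1.** *Let $A$ be a regular Noetherian domain containing $k$, and let $\Phi$ be an exponential matrix with $\rho$ parameters over $A$. There is a prime $P$ of height $5\rho+4$, in a polynomial ring over $A$ in $17\rho+11$ variables, such that*
$$\mu(\ker\Phi(\mathbf D))\le C\,n^{12\rho+5}\,\mu(P^{(n)})$$
*for all $n\ge1$ and all $\mathbf D\in\{1,4,7,\dots,3n+1\}^\rho$. The constant $C$ depends only on the format of $\Phi$.*

The proof needs three lemmas. Let $K=k(\tau)$, where $\tau$ is an indeterminate.

### 3.1. A linear system whose restriction has only two monomials

Consider the nine points
$$(1:\tau^i:0),\qquad(0:1:\tau^i),\qquad(\tau^i:0:1)\qquad(i=1,2,3)$$
of $\mathbb P^2_K$, with ideals $\mathfrak q_1,\dots,\mathfrak q_9\subset K[X]=K[X_1,X_2,X_3]$. Let $Y$ be a second triple of variables. Let $\mathcal Q$ be the set of the $81$ ideals $\mathfrak q_\nu(X)+\mathfrak q_{\nu'}(Y)$ of $K[X,Y]$. Each is generated by four linear forms.

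For $j\ge0$, let $W_j$ be the space of forms of degree $3j+1$ in $\bigcap_{Q\in\mathcal Q}Q^j$.

**Lemma 3.2.** *The substitution $X=(\alpha,0,0)$, $Y=(\beta,0,0)$ maps $W_j$ onto $K\alpha^{3j+1}\oplus K\beta^{3j+1}$.*

*Proof.* Put $J_a=\bigcap_\nu\mathfrak q_\nu^a$, and let $e_1,e_2,e_3$ be the standard basis of $K^3$.

*Claim 1. If $a\ge1$, $d\le3a$ and $F\in(J_a)_d$, then $F(e_1)=0$.*

The form $F(X_1,X_2,0)$ is divisible by $\prod_{i=1}^3(X_2-\tau^iX_1)^a$. If $d<3a$, it is zero. If $d=3a$, we get $F(e_1)=(-\tau^6)^aF(e_2)$. The other two coordinate lines give $F(e_2)=(-\tau^6)^aF(e_3)$ and $F(e_3)=(-\tau^6)^aF(e_1)$. Since $(-\tau^6)^{3a}\ne1$, the claim follows.

*Claim 2. For $a\ge0$, the space $(J_a)_{3a+1}$ has dimension $3a+3$, and evaluation at $e_1,e_2,e_3$ maps it onto $K^3$.*

This is clear for $a=0$. For $a\ge1$, a form in the kernel has at least $3a+2$ zeros, counted with multiplicity, on each coordinate line. So the kernel is $X_1X_2X_3\,(J_{a-1})_{3a-2}$, which has dimension $3a$ by induction. Counting conditions gives
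$$\dim(J_a)_{3a+1}\ge\binom{3a+3}2-9\binom{a+1}2=3a+3,$$
which proves the claim.

The space $W_j$ is bigraded in $X$ and $Y$. It contains $(J_j)_{3j+1}$ in either set of variables, so by Claim 2 its image contains $\alpha^{3j+1}$ and $\beta^{3j+1}$.

Now let $F\in W_j$ have bidegree $(d,d')$ with $d,d'>0$. Put $a=\lceil d/3\rceil$ and $b=\lceil d'/3\rceil$. Then $a+b\le(3j+5)/3$, so $a+b\le j+1$. Hence
$$F\in\mathfrak q_\nu(X)^a+\mathfrak q_{\nu'}(Y)^b\quad\text{for all }\nu,\nu'.$$
The natural map
$$K[X]/J_a\otimes_KK[Y]/J_b\longrightarrow\bigoplus_{\nu,\nu'}K[X]/\mathfrak q_\nu^a\otimes_KK[Y]/\mathfrak q_{\nu'}^b$$
is injective. Therefore $F\in(J_a)_d\otimes K[Y]_{d'}+K[X]_d\otimes(J_b)_{d'}$. By Claim 1, $F(e_1,e_1)=0$, so $F$ maps to zero. ∎

### 3.2. Linear equations as vanishing conditions

Let $A$ be a $K$-algebra. Consider an $m'\times m$ exponential matrix in which each entry has a single term:
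$$\Phi(\mathbf D)=\big(c_{la}\,\mathbf f_{la}^{\mathbf D}\big)_{1\le l\le m',\ 1\le a\le m}.\tag{2}$$
Take variables $\alpha_i,\beta_i$ $(1\le i\le\rho)$ and $\eta_0,\eta_1,\zeta,\xi$. Let $\overline W_{\mathbf D}$ be the $A$-module of polynomials
$$\sum_{\epsilon\in\{0,1\}}\ \sum_{\gamma_i\in\{\alpha_i,\beta_i\}}\eta_\epsilon\,\gamma_1^{D_1}\cdots\gamma_\rho^{D_\rho}\,p_{\epsilon,\gamma}(\zeta,\xi),$$
where each $p_{\epsilon,\gamma}\in A[\zeta,\xi]$ has degree less than $m$ in $\zeta$ and less than $m'$ in $\xi$.

**Lemma 3.3.** *There is a finite set $\Pi$ of $A$-valued points, independent of $\mathbf D$, such that the submodule of $\overline W_{\mathbf D}$ vanishing on $\Pi$ is isomorphic to $\ker\Phi(\mathbf D)$. At every point of $\Pi$, each of the pairs $(\alpha_i,\beta_i)$ and $(\eta_0,\eta_1)$ contains a unit.*

*Proof.* Setting each of these pairs equal to $(1,0)$ or $(0,1)$ selects a single coefficient $p_{\epsilon,\gamma}$. Since $K$ is infinite and the degrees in $\zeta,\xi$ are bounded, finitely many $K$-points, independent of $\mathbf D$, impose exactly the following conditions:

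- all coefficients other than $p_{0,\alpha}$ and $p_{1,\beta}$ vanish;
- $p_{0,\alpha}(\zeta,\tau^l)=0$ for $m'<l<2m'$;
- $p_{1,\beta}(\tau^{m+1},\xi)=0$.

Put $G(\xi)=\prod_{m'<l<2m'}(\xi-\tau^l)$, which has degree $m'-1$. The polynomials satisfying these conditions are exactly
$$\eta_0\,\alpha^{\mathbf D}G(\xi)U(\zeta)+\eta_1\,\beta^{\mathbf D}V(\zeta,\xi)\quad\text{with}\quad V(\tau^{m+1},\xi)=0,$$
where $U$ and $V$ obey the degree bounds.

Lagrange interpolation gives nonzero $\lambda_a\in K$ such that $p(\tau^{m+1})=\sum_{a=1}^m\lambda_ap(\tau^a)$ whenever $\deg p<m$. Thus
$$v_a=\lambda_aU(\tau^a),\qquad v_{la}=\lambda_aV(\tau^a,\tau^l)/G(\tau^l)\qquad(1\le a\le m,\ 1\le l\le m')$$
are coordinates on this module, subject only to $\sum_av_{la}=0$ for each $l$.

For each pair $(l,a)$, add the point
$$\alpha=\mathbf f_{la},\quad\beta=(1,\dots,1),\quad(\eta_0,\eta_1)=(c_{la},-1),\quad\zeta=\tau^a,\quad\xi=\tau^l.$$
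Vanishing there means $v_{la}=c_{la}\mathbf f_{la}^{\mathbf D}v_a$. Eliminating the $v_{la}$ leaves exactly $\Phi(\mathbf D)v=0$. ∎

### 3.3. From an arrangement to a prime ideal

**Lemma 3.4.** *Let $S=A[y_1,\dots,y_N]$, where $A$ is a regular domain. Let $I=Q_1\cap\dots\cap Q_s$, where each $Q_i$ is generated by $c$ members of some $A$-basis of the linear forms. Then there is a prime $P\subset S[z_1,\dots,z_c]$ of height $c$ with $\mu(P^{(n)})\ge\mu(I^{(n)})$ for all $n$.*

*Proof.* We may assume that the $Q_i$ are distinct. Let $\ell_{i1},\dots,\ell_{ic}$ be the given generators of $Q_i$. Choose $g_i\in\bigcap_{l\ne i}Q_l\setminus Q_i$, and put
$$F_\kappa=\sum_ig_i^2\ell_{i\kappa}\in I\qquad(1\le\kappa\le c).$$
Then $F_\kappa\equiv g_i^2\ell_{i\kappa}\pmod{Q_i^2}$. So $F=(F_1,\dots,F_c)$ generates $IS_{Q_i}$, and the Jacobian matrix $\partial F/\partial y$ has rank $c$ modulo each $Q_i$.

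By prime avoidance there is $\Delta\notin\bigcup_iQ_i$ lying both in $(F):I$ and in the ideal of $c\times c$ minors of $\partial F/\partial y$. The ideal $IS_\Delta=(F)S_\Delta$ is a complete intersection in a regular ring, so its powers are unmixed. Hence
$$I^{(n)}=(F)^n:\Delta^\infty.\tag{3}$$

Let $P$ be the kernel of the map $S[z]\to S_\Delta$ sending $z_\kappa$ to $-F_\kappa/\Delta^2$. In $S_\Delta[z]$ it is generated by the polynomial coordinates $z_\kappa+F_\kappa/\Delta^2$. Thus $P$ is prime of height $c$, and
$$P^{(n)}=(F+\Delta^2z)^n:\Delta^\infty.\tag{4}$$

By Cramer's rule there is an $N\times c$ matrix $\Gamma$ over $S$ with $(\partial F/\partial y)\Gamma=\Delta\cdot\mathrm{Id}_c$. For a vector $u$ of $c$ variables, Taylor expansion gives
$$F(y+\Delta\Gamma u)=F(y)+\Delta^2\big(u+\Theta(u)\big),$$
where the entries of $\Theta$ lie in $(u)^2S[u]$. By the formal inverse function theorem, the equation $u+\Theta(u)=z$ has a solution $u$ with entries in $(z)S[[z]]$.

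Let $\sigma$ be the continuous endomorphism of $S[[z]]$ that fixes $A$ and $z$ and sends $y$ to $y+\Delta\Gamma u$. It induces the identity on the $(z)$-adic associated graded ring, so it is an automorphism. Moreover,
$$\sigma(F)=F+\Delta^2z,\qquad\sigma(\Delta)\in\Delta\cdot\big(1+(z)\big).$$
Saturation commutes with flat base change, so (3) and (4) give $\sigma(I^{(n)}S[[z]])=P^{(n)}S[[z]]$. Since $S\to S[[z]]$ is faithfully flat,
$$\mu(I^{(n)})=\mu(P^{(n)}S[[z]])\le\mu(P^{(n)}).\qquad∎$$

### 3.4. Proof of Theorem 3.1

*Reductions.* Replace the unknown vector by $h$ copies $v_1,\dots,v_h$, with the equations $v_1=\dots=v_h$ and $\sum_i\mathbf f_i^{\mathbf D}\Phi_iv_i=0$. This preserves the kernel and puts $\Phi$ in the form (2), with $m$ and $m'$ depending only on the format.

Put $A'=A\otimes_kK$. This is a localization of $A[\tau]$, hence a regular domain. It is faithfully flat over $A$, so extending scalars to $A'$ does not change $\mu(\ker\Phi(\mathbf D))$.

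*The arrangement.* Let $S_0$ be the polynomial ring over $A'$ on $\rho+3$ blocks of variables. These are the $\rho$ blocks $(X^{(i)},Y^{(i)})$ of six variables each, and the three pairs $(\eta_0,\eta_1)$, $(\zeta_0,\zeta_1)$, $(\xi_0,\xi_1)$. Grade $S_0$ by the degrees in the blocks. For $1\le i\le\rho$, let $\mathcal Q_i$ be the copy of $\mathcal Q$ in the $i$th block, extended to $S_0$.

Take $\Pi$ from Lemma 3.3, applied over $A'$. Regard its points as points for the variables of $S_0$ through the substitution
$$X^{(i)}=(\alpha_i,0,0),\quad Y^{(i)}=(\beta_i,0,0),\quad(\zeta_0,\zeta_1)=(1,\zeta),\quad(\xi_0,\xi_1)=(1,\xi).\tag{5}$$
Each $\pi\in\Pi$ has a unit coordinate in every block. Requiring each block to be proportional to the corresponding block of $\pi$ therefore gives $5\rho+3$ linear forms that are part of a basis. Let $Q_\pi$ be the ideal they generate. A multihomogeneous form lies in $Q_\pi$ exactly when it vanishes at $\pi$. Put $\mathcal Q_0=\{Q_\pi:\pi\in\Pi\}$.

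Let $S=S_0[w_0,\dots,w_\rho,u_1,\dots,u_{5\rho-1}]$, which has $12\rho+6$ variables over $A'$. Define
$$I=\bigcap_{Q\in\mathcal Q_0}(Q,w_0)\ \cap\ \bigcap_{i=1}^\rho\bigcap_{Q\in\mathcal Q_i}(Q,w_i,u_1,\dots,u_{5\rho-1}).$$
All the displayed ideals are linear primes of height $5\rho+4$, and $I^{(n)}$ is the intersection of their $n$th powers. The ideal $I$ does not depend on $n$ or $\mathbf D$.

*A graded piece.* Write $D_i=3j_i+1$ with $0\le j_i\le n$, and put $j_0=1$. For $F\in S_0$,
$$F\prod_{i=0}^\rho w_i^{\,n-j_i}\in I^{(n)}\iff F\in Q^{j_i}\ \text{ for all }0\le i\le\rho\text{ and all }Q\in\mathcal Q_i.\tag{6}$$
Let $\mathcal N$ be the $A'$-module of forms $F$ of multidegree $(D_1,\dots,D_\rho,1,m-1,m'-1)$ satisfying (6). The conditions with $i\ge1$ define the module
$$A'\otimes_KW_{j_1}\otimes\dots\otimes W_{j_\rho}\otimes K[\eta_0,\eta_1]_1\otimes K[\zeta_0,\zeta_1]_{m-1}\otimes K[\xi_0,\xi_1]_{m'-1}.$$
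By Lemma 3.2, the substitution (5) maps this module onto $\overline W_{\mathbf D}$. The conditions with $i=0$ say that the image vanishes on $\Pi$. By Lemma 3.3, $\mathcal N$ therefore surjects onto $\ker\Phi(\mathbf D)\otimes_AA'$.

The ideal $I^{(n)}$ is homogeneous in each block and in each variable $w_i$ and $u_l$. By (6), $\mathcal N$ is isomorphic to one of its multigraded components. So $\mathcal N$ is a direct summand of $(I^{(n)})_T$ for a total degree $T$ with $T+1\le(4\rho+m+m')n$. Now (1) gives
$$\mu(\ker\Phi(\mathbf D))\le\big((4\rho+m+m')n\big)^{12\rho+5}\mu(I^{(n)}).$$

Apply Lemma 3.4 to $I$, which adds $5\rho+4$ variables. Then contract the resulting prime to the polynomial ring over $A[\tau]$. Contraction from a localization preserves the height and cannot decrease $\mu$ of the symbolic powers. The number of variables over $A$ is $(12\rho+6)+(5\rho+4)+1=17\rho+11$. ∎

### 3.5. Homogenization and completion

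**Lemma 3.5.** *Let $B$ be $k$ or $k[[t_1,\dots,t_4]]$, and let $P\subset B[x_1,\dots,x_s]$ be prime. Its homogenization $P^*\subset T=B[x_0,\dots,x_s]$ and the extension $\widehat P=P^*B[[x_0,\dots,x_s]]$ are primes of the same height as $P$, and*
$$\mu(\widehat P^{(n)})=\mu\big((P^*)^{(n)}\big)\ge\mu(P^{(n)}).$$

*Proof.* We have $T[x_0^{-1}]=B[x_1/x_0,\dots,x_s/x_0][x_0^{\pm1}]$, and $P^*$ is the contraction of the extension of $P$ to this ring. This proves the assertions about $P^*$.

The ring $\widehat T=B[[x_0,\dots,x_s]]$ is the completion of $T$ at its homogeneous maximal ideal. The quotient $\widehat T/\widehat P=\prod_j(T/P^*)_j$ is a domain, as one sees from lowest-degree terms. By flatness, $\widehat P$ has the same height as $P^*$, and $(P^*)^{(n)}\widehat T$ is $\widehat P$-primary. Hence $(P^*)^{(n)}\widehat T=\widehat P^{(n)}$. ∎

## 4. Proof of Theorem B

**Lemma 4.1.** *For every one-parameter exponential matrix $\Phi$ over $A$, there is a one-parameter exponential matrix $\Psi$ over $A[x,y]$ such that $\mu(\ker\Psi(D))\ge\mu(\ker\Phi(D^2))$ for all $D\ge1$.*

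*Proof.* Write $\Phi(D)=\sum_if_i^D\Phi_i$. Let $\Psi(D)$ be the matrix of the following system in unknown vectors $v,v_i,g_i$:
$$x^Dv-y^Dv_i=(x-f_i^Dy)g_i\quad\text{for all }i,\qquad\sum_i\Phi_iv_i=0.$$
Given a solution, substitute $x=f_i^Dy$ in the $i$th equation, cancel $y^D$, and set $y=0$. This gives $v_i(0,0)=f_i^{D^2}v(0,0)$. Hence $v(0,0)\in\ker\Phi(D^2)$.

Conversely, every $v\in\ker\Phi(D^2)$ extends to a solution with $v_i=f_i^{D^2}v$, because $x-f_i^Dy$ divides $x^D-(f_i^Dy)^D$. So $\ker\Phi(D^2)$, with $x$ and $y$ acting as zero, is a quotient of $\ker\Psi(D)$. ∎

Start with the row $(t_1^D,\dots,t_4^D,q)$ over $k[t_1,\dots,t_4]$ and apply Lemma 4.1 $r$ times. By Lemma 2.1 we obtain an exponential matrix $\Psi$, over a polynomial ring in $2r+4$ variables, with
$$\mu(\ker\Psi(D))\ge2D^{2^r}-1\ge D^{2^r}.$$
Apply Theorem 3.1 with $\rho=1$ and $D=3n+1$, and then homogenize by Lemma 3.5. The result is a homogeneous prime of height $9$ in $(2r+4)+28+1=2r+33$ variables with
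$$\mu(P^{(n)})\ge C^{-1}n^{-17}(3n+1)^{2^r}.\qquad∎$$

## 5. Proof of Theorem A

For a real number $\theta>0$, put
$$H_\theta(t)=\sum_{m\ge0}t^{\,m+\lfloor m\theta\rfloor}\in k[[t]].$$
The exponents increase strictly. So in every characteristic $H_\theta$ determines the sequence $\lfloor m\theta\rfloor$, and hence determines $\theta$.

Let $B=k[[t_1,\dots,t_4]]$. Define an exponential matrix $\Phi_\theta(N,J)$ over $B[x,y]$ by the following system in the unknowns $c$ and $a_i,b_i,g_i,g_i',h_i$ $(1\le i\le4)$:
$$y(x^N-t_iy^N)g_i+y(y^J-t_ix^J)h_i=y^{N+J}a_i,\tag{7}$$
$$yh_i-y^Nb_i=(x-y)g_i',\tag{8}$$
$$\sum_{i=1}^4\big(b_i-H_\theta(t_i)a_i\big)+cq=0.\tag{9}$$
It has two parameters, $N$ and $J$, and its format does not depend on $\theta$.

**Lemma 5.1.** *Suppose $J/N\ne\theta$, and let $M=\operatorname{ord}_t(H_{J/N}-H_\theta)$. Then $\mu(\ker\Phi_\theta(N,J))\ge2M-1$.*

*Proof.* Grade by degree in $x,y$. Call a solution *basic* if it is homogeneous, with $a_i,b_i,c$ of degree $0$, with $g_i$ of degree $J-1$, and with $h_i,g_i'$ of degree $N-1$. The components of these degrees in any solution form a basic solution.

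For a basic solution, set $y=1$. Equation (7) says that $(1-t_ix^J)h_i=a_i$ in $B[x]/(x^N-t_i)$. This ring is $t_i$-adically complete and has $B$-basis $1,x,\dots,x^{N-1}$. Expanding the geometric series gives
$$h_i(x,1)=a_i\sum_{m\ge0}t_i^{\,m+\lfloor mJ/N\rfloor}\,x^{\,mJ\bmod N}.$$
Equation (8) then gives $b_i=h_i(1,1)=H_{J/N}(t_i)a_i$.

Conversely, for any $a_i\in B$, define $h_i$ and $b_i$ by these formulas. Division by the monic polynomials $x^N-t_i$ and $x-1$, followed by homogenization, gives $g_i$ and $g_i'$ of the required degrees satisfying (7) and (8).

In view of (9), taking the constant terms of $(a_1,\dots,a_4,c)$ therefore maps $\ker\Phi_\theta(N,J)$ onto the module of relations on
$$(H_{J/N}-H_\theta)(t_1),\ \dots,\ (H_{J/N}-H_\theta)(t_4),\ q.$$
Here $1\le M<\infty$, and the first four elements are unit multiples of the $t_i^M$. Lemma 2.1 applies. ∎

We now choose two real numbers $\theta_0,\theta_1$ such that, at every scale, one of them has an extremely good rational approximation.

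Let $C$ be the constant of Theorem 3.1 for the format of a block sum $\Phi_{\theta_0}\oplus\Phi_{\theta_1}$. It is independent of $\theta_0$ and $\theta_1$. Choose a nondecreasing function $\varphi:\mathbb Z_{>0}\to\mathbb Z_{>0}$ with $\varphi(n)\ge Cn^{29}\psi(n)$. Choose powers of four $1=N_0<N_1<N_2<\cdots$ with
$$N_{i+2}>4N_i\,\varphi(N_{i+1}).$$
For $\epsilon\in\{0,1\}$ and $i\ge0$, define $\theta_\epsilon$ and $J_i$ by
$$\theta_\epsilon=1+3\sum_{\substack{l\ge1\\ l\equiv\epsilon\ (2)}}\frac1{N_l},\qquad\frac{J_i}{N_i}=1+3\sum_{\substack{1\le l\le i\\ l\equiv i\ (2)}}\frac1{N_l}.$$
Then $J_i$ is an integer, $J_i\equiv N_i\equiv1\pmod3$, and $J_i\le2N_i$.

Given $n\ge1$, choose $i$ with $N_i\le n<N_{i+1}$, and let $\epsilon\equiv i\pmod2$. Both $N_i$ and $J_i$ belong to $\{1,4,\dots,3n+1\}$. Also,
$$0<\theta_\epsilon-\frac{J_i}{N_i}\le\frac4{N_{i+2}}<\frac1{N_i\varphi(n)}.$$
The fractional part of $mJ_i/N_i$ is at most $1-1/N_i$. Hence $\lfloor m\theta_\epsilon\rfloor=\lfloor mJ_i/N_i\rfloor$ for $0\le m\le\varphi(n)$. The nonzero series $H_{J_i/N_i}-H_{\theta_\epsilon}$ therefore has order greater than $\varphi(n)$. By Lemma 5.1,
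$$\mu\big(\ker(\Phi_{\theta_0}\oplus\Phi_{\theta_1})(N_i,J_i)\big)\ge\varphi(n).$$

Theorem 3.1 with $\rho=2$ gives a prime $P$ of height $14$, in $45$ variables over $B[x,y]$, such that
$$\mu(P^{(n)})\ge\frac{\varphi(n)}{Cn^{29}}\ge\psi(n)\quad\text{for all }n\ge1.$$
Lemma 3.5 transfers it to a power series ring in $4+2+45+1=52$ variables. ∎

## 6. Proof of Theorem C

We first pass from symbolic powers to anticanonical powers. This step works in any characteristic. For a normal domain with canonical module $\omega$, write $\omega^{(-n)}$ for its $(-n)$th reflexive power.

**Proposition 6.1.** *Let $P$ be a prime of height $c\ge3$ in $S=k[[x_1,\dots,x_d]]$. There is a complete normal local domain $R$ of dimension $d+1$, with coefficient field $k$, such that*
$$\mu(\omega_R^{(-n)})\ge\mu\big(P^{((c-2)n)}\big)\quad\text{for all }n\ge1.$$

*Proof.* Since $S$ is excellent, there is an ideal $\mathfrak b\supsetneq P$ such that $S/P$ is regular outside $V(\mathfrak b)$. Let $Y\to\operatorname{Spec}S$ be the normalized blowup of $P\mathfrak b$. Write
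$$P\mathcal O_Y=\mathcal O_Y(-E),\qquad\mathfrak b\mathcal O_Y=\mathcal O_Y(-G).$$
Outside $\operatorname{Supp}G$, the scheme $Y$ is the blowup of a regular center of codimension $c$. Let $E_0$ be the closure of the exceptional divisor of that blowup. Its valuation is the $P$-adic order. We can write
$$E=E_0+Z_1,\qquad K_Y=(c-1)E_0+Z_2,$$
with $Z_1$ and $Z_2$ supported on $\operatorname{Supp}G$. Choose $N\ge1$ such that $Z=Z_1-Z_2+NG$ is effective.

Put $\mathfrak a=P\mathfrak b^N$ and $L=\mathfrak a\mathcal O_Y=\mathcal O_Y(-E-NG)$. Then $Y$ is also the normalized blowup of $\mathfrak a$, and
$$\mathcal R=\bigoplus_{j\ge0}H^0(Y,L^j)$$
is the normalized Rees algebra of $\mathfrak a$. It is a normal domain of dimension $d+1$, finitely generated over $S$.

Let $V=\operatorname{Spec}_Y\bigoplus_{j\ge0}L^j$, with projection $\pi:V\to Y$. The natural map $V\to\operatorname{Spec}\mathcal R$ is an isomorphism away from the zero locus of $\mathcal R_+$. It is also an isomorphism over $\operatorname{Spec}S\setminus V(P)$.

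The remaining closed set, defined by $P+\mathcal R_+$, has codimension $c+1$. Its preimage is the zero section over $\operatorname{Supp}E$, which has codimension two in $V$. Reflexive powers of the canonical module of $\mathcal R$ can therefore be computed on $V$. Since $\omega_V=\pi^*(\omega_Y\otimes L)$,
$$\omega_{\mathcal R}^{(-n)}\cong\bigoplus_{j\ge0}H^0\big(Y,\mathcal O_Y(-nK_Y)\otimes L^{j-n}\big).$$

The component $j=0$ is a quotient of this graded module. It equals
$$H^0\big(Y,\mathcal O_Y(-(c-2)nE_0+nZ)\big)=P^{((c-2)n)}.$$
To see this equality, note that a section is regular outside $V(P)$ and so belongs to $S$. On elements of $S$ the effective divisor $nZ$ imposes no condition, and $E_0$ is not a component of $Z$. Only the condition on the $P$-adic order remains.

Let $R$ be the completion of $\mathcal R$ at its homogeneous maximal ideal. It is a normal domain by excellence. Canonical modules and reflexive powers commute with this completion, so the inequality follows. ∎

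Now let $\operatorname{char}k=p$. For a complete normal local domain $R$ of characteristic $p$, let $\mathcal F^e$ be the module of $p^e$-linear endomorphisms of the injective hull of its residue field. Composition makes $\bigoplus_e\mathcal F^e$ a graded ring, with $\mathcal F^0=R$ and $\phi r=r^{p^e}\phi$ for $\phi\in\mathcal F^e$.

For $e\ge1$, let $c_e$ be the minimal number of generators of the left $R$-module
$$\mathcal F^e\Big/\sum_{0<i<e}\mathcal F^i\mathcal F^{e-i}.$$
By definition [EY, §2], the Frobenius complexity is infinite if there is no $b$ with $c_e=O(b^e)$. Katzman, Schwede, Singh and Zhang [KSSZ, Theorem 3.3] proved that $\mathcal F^e\cong\omega_R^{(1-p^e)}$ as a left $R$-module.

Take $P$ from Theorem A with $\psi(n)=2^n$, and take $R$ from Proposition 6.1. Then $\dim R=53$, and
$$\mu(\mathcal F^e)\ge2^{12(p^e-1)}\quad\text{for all }e\ge1.\tag{10}$$

Suppose the Frobenius complexity of $R$ were not infinite. Then some $b$ would satisfy $c_e\le b^e$ for all $e\ge1$. In each degree $e$, lift $c_e$ generators of the quotient above to $\mathcal F^e$. Since $\phi r=r^{p^e}\phi$, the products of these lifts of total degree $e$ generate $\mathcal F^e$ as a left module. Hence
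$$\mu(\mathcal F^e)\le\sum_{s\ge1}\ \sum_{\substack{e_1+\dots+e_s=e\\ e_i\ge1}}c_{e_1}\cdots c_{e_s}\le2^{e-1}b^e.$$
This contradicts (10) for large $e$. ∎
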